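\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}

\title{Joining arbitrary past and future motions of the $n$-body problem with three small bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take two solutions of the Newtonian $n$-body problem, in the plane or in space, with $n\ge3$ arbitrary masses and with the same energy and angular momentum. We add three bodies whose masses, and whose initial and final kinetic energies, are arbitrarily small. We prove that the enlarged problem has a collision-free solution along which the $n$ bodies follow the past of the first solution and later the future of the second, as closely and for as long as one wishes. In particular, any two bounded motions, for instance two KAM tori, are connected in this way, and every bounded motion can be broken into prescribed binaries and single bodies. In the plane, one small body suffices to take any state to a configuration of arbitrarily large diameter. The proofs rest on a shadowing theorem for a control system whose controls are repulsive forces, and on the linear symplectic structure of Newton's equations.
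\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A light body between massive ones}

We begin with an example. Two bodies are at distance $r$. A third one, of very small mass $\mu$ and very large speed $V$, travels back and forth between them, turning around each along a narrow hyperbola. Every turn transmits a momentum $2\mu V$, and each body is visited once in a time $2r/V$. The two bodies therefore feel a mean repulsion $\mu V^2/r=2e/r$, where $e$ is the kinetic energy of the light body. If $\mu\to0$ with $e$ fixed, this force survives.

When there are more massive bodies, a tiny change of impact parameter sends the light one, which we call the \emph{messenger}, to any of them. If it spends a fraction $\alpha_{ij}$ of its time between bodies $i$ and $j$, one expects the equations
\begin{equation}\label{eq:control}
m_i\ddot q_i=\nabla_iU+2e\sum_{j\ne i}\alpha_{ij}(t)\,\frac{q_i-q_j}{r_{ij}^2},\qquad e=\E-H .
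\end{equation}
Here $r_{ij}=|q_i-q_j|$, $U=\sum_{i<j}m_im_j/r_{ij}$, $H$ is the energy of the massive bodies and $\E$ is the total energy. This is a rather constrained control system. The forces are only repulsive, they cannot be switched off, and the energy $e$ that sets their size comes from the massive bodies themselves.

\subsection{Pushed motions and their shadowing}

The paper contains two general results. Theorem~\ref{thm:shadow} says that every solution of \eqref{eq:control} is shadowed by true collision-free solutions of Newton's equations. Theorem~\ref{thm:pushed} says that repulsive forces of unconstrained size can join any past motion to any future motion with the same angular momentum. Two further small bodies, placed far away, close the gap between these statements. They supply the energy that is needed and take it back, and they keep the messenger busy when it is not needed.

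Several of the ideas have a history. Chains of near collisions were shadowed in \cite{BM,BN,Bo}, and their high energy limit is the point billiard of \cite{FKM}. In our setting the number of encounters tends to infinity as $\mu\to0$, and their total effect on the massive bodies stays of order one. A messenger, and a binary used as a source of energy, are the basic devices in the construction of singularities \cite{MM,Xia,Xue}. The force $2e/r$ is the pressure of the adiabatic piston \cite{NS}, and changing the energy of a particle by choosing its itinerary is the idea of \cite{GT}. Moving a planet by repeated asteroid encounters was proposed in \cite{KLA}. Writing Newton's equations as a linear system with variable coefficients goes back to Wintner and Conley, see \cite{AC}. The change of scale in Section~\ref{sec:inflate} is of the type used by Meshchersky for variable masses.

\subsection{Prescribed past and future in the $(n+3)$-body problem}

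Since Chazy's classification of final motions \cite{Ch}, a central question has been which past and future behaviours one solution can combine. For three bodies, answers were given by Sitnikov and Alekseev \cite{Si,Al} and by Moeckel \cite{Mo} under restrictions on the masses, and by Guardia, Mart\'in, Paradela and Seara \cite{GMPS} for any masses that are not all equal. For more bodies the possible behaviours are described in \cite{MS}. Baldom\'a, Fontich and Mart\'in \cite{BFM20,BFM} constructed solutions in which $n$ bodies tend to a KAM torus \cite{A63,Fe,CP} while one body, or two small bodies, escape parabolically. In \cite{BFM} they point to the combination of a past and a future behaviour as an important question. We show that, once small bodies are allowed, no restriction remains beyond the classical integrals.

We say that body $k$ is \emph{$\eps$-outgoing} if
\[
|q_k-q_l+t(\dot q_k-\dot q_l)|>(1+t)/\eps\qquad\text{for all } l\ne k,\ t\ge0 .
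\]
It is \emph{$\eps$-incoming} if this holds after reversing all velocities. Such a body is far from all the others. Solutions are free of collisions unless we say otherwise, and given motions of the $n$ bodies have their centre of mass at rest at the origin.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $d\in\{2,3\}$ and $m_1,\dots,m_n>0$. Let $\gamma^-(t)$, $t\le0$, and $\gamma^+(t)$, $t\ge0$, be solutions of the $n$-body problem in $\R^d$ with the same energy and angular momentum. There is $T_0$ with the following property. Let $T>T_0$ and $\eps>0$. If $\nu$ is small enough, and $\mu$ is small enough depending on $\nu$, then the problem with masses $m_1,\dots,m_n,\nu,\nu,\mu$ has a solution on an interval $[t^-,t^+]$ such that:
\begin{enumerate}
\item[(1)] The positions and velocities of the first $n$ bodies at $t^\pm$ are $\eps$-close to $\gamma^\pm(\pm T)$. For $0\le t\le T-T_0$, their positions at $t^\pm\mp t$ are $\eps$-close to those of $\gamma^\pm(\pm T\mp t)$.
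\item[(2)] The three small bodies are $\eps$-incoming at $t^-$ and $\eps$-outgoing at $t^+$. At both times their kinetic energies are less than $\eps$.
\end{enumerate}
One can take any $T_0>1+2R^3/M$, where $M=\sum m_i$ and $R$ bounds the mutual distances along $\gamma^\pm$ for $|t|\le1$. The solutions $\gamma^\pm$ need only be defined for $|t|\le T$.
\end{theorem}

Nothing is assumed about the type of $\gamma^\pm$: they may be bounded, parabolic, oscillatory or hyperbolic. Equality of the energies is forced by (2). If the messenger may carry an energy of order one, that hypothesis can be dropped and two small bodies suffice (Remark~\ref{rem:two}).

\begin{corollary}\label{cor:bounded}
Let $x^-$ and $x^+$ be states with the same energy and angular momentum. Assume that the solution through $x^-$ is defined and bounded for $t\ge0$, and the one through $x^+$ for $t\le0$. For every $\eps>0$, and small $\nu,\mu$ as above, there is a solution satisfying (2) along which the first $n$ bodies go from $\eps$-close to $x^-$ to $\eps$-close to $x^+$.
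\end{corollary}

This applies to any two KAM tori with the same energy and angular momentum, however far apart they are.

For some final motions the conclusion holds for all time. A \emph{channel} is a partition of $\{1,\dots,n\}$ into pairs and singletons. It is \emph{open} at energy $E$ if $E>0$ or if it contains a pair. A solution of the $(n+3)$-body problem \emph{ends} in a channel if, as $t\to+\infty$, the two bodies of each pair stay at bounded distance and all other mutual distances grow at least linearly. It \emph{begins} in the channel if this holds as $t\to-\infty$.

\begin{corollary}\label{cor:channels}
Fix an energy $E$, an angular momentum $J$, two channels $\mathcal P^\pm$ open at $E$, and $\eps>0$. For small $\nu,\mu$ as above, there is a solution defined for all time that begins in $\mathcal P^-$ and ends in $\mathcal P^+$. It satisfies (2) at two times at which the first $n$ bodies have energy and angular momentum $\eps$-close to $E$ and $J$.

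Moreover, let $x^-$ be a state of energy $E$ with bounded forward orbit. Then there is a solution satisfying (2) that starts $\eps$-close to $x^-$ and ends in $\mathcal P^+$.
\end{corollary}

If one only wants instability, the messenger alone is enough.

\begin{theorem}\label{thm:one}
Let $x$ be any state of the planar $n$-body problem, with $n\ge3$ arbitrary masses, and let $\eps,R>0$. For all small $\mu$, the problem with one additional body of mass $\mu$ has a solution with the following properties. Initially the $n$ bodies are $\eps$-close to $x$, and the additional body is $\eps$-incoming with kinetic energy less than $\eps$. At a later time two of the $n$ bodies are at distance greater than $R$.
\end{theorem}

These results are related to Arnold's conjecture on instability in the $n$-body problem \cite{A64}, and to Herman's question whether the bounded orbits are nowhere dense \cite{He}. In the unrestricted problem, Clarke, F\'ejoz and Guardia \cite{CFG} obtain large changes of orbital elements in hierarchical systems. Capi\'nski and Gidea \cite{CG} obtain a change of order one in the energy per unit mass of a small body, while the primaries hardly change. Here the massive bodies themselves are moved arbitrarily, with no condition on their masses or their motion.

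Two limitations should be stated. First, our small bodies have small energy but large speed, they undergo near collisions, and their masses depend on the data. We therefore do not settle Herman's question for a fixed set of bodies. Second, outside the channels of Corollary~\ref{cor:channels}, the motions $\gamma^\pm$ are followed for an arbitrarily long finite time; we do not claim exact asymptotics.

\subsection{Structure of the paper}

Section~\ref{sec:general} fixes the notation and states the two general results. They are proved in Sections~\ref{sec:shadow} and~\ref{sec:pushed}, which are independent of each other. Section~\ref{sec:appl} deduces the results of this introduction. Two auxiliary lemmas are proved in the appendices.

\section{Pushed motions of a system of bodies}\label{sec:general}

\subsection{Notation and a genericity remark}\label{sec:not}

Throughout, $d\in\{2,3\}$. A \emph{state} of $N$ bodies is a pair $x=(q,v)$ of positions and velocities with all $r_{ij}>0$. We write
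\[
H=\tfrac12\sum m_i|v_i|^2-U,\qquad J=\sum m_i\,q_i\wedge v_i,\qquad I=\sum m_i|q_i|^2 .
\]

Let $\dot x=F(t,x)$ be smooth in $x$, and bounded and measurable in $t$. Near a given solution its flow $\varphi_t$ is defined, and $(t,x)\mapsto\varphi_t^{-1}(x)$ is locally Lipschitz. Hence almost every trajectory avoids a given submanifold of codimension at least two. Likewise, at a given time almost every trajectory avoids a given hypersurface.

\subsection{Set up}

A \emph{pushed motion} is a curve of states, defined on a compact interval, that solves
\begin{equation}\label{eq:pushed}
m_i\ddot q_i=\nabla_iU+\sum_{j\ne i}w_{ij}(t)\frac{q_i-q_j}{r_{ij}^2}
\end{equation}
for some bounded measurable weights $w_{ij}=w_{ji}\ge0$. It is \emph{admissible} if there is a constant $\E$ such that $e:=\E-H>0$ and $\sum_{i<j}w_{ij}=2e$.

Admissible motions are thus the solutions of \eqref{eq:control} with $e>0$ and with $\alpha(t)$ in the simplex $\{\alpha_{ij}\ge0,\ \sum_{i<j}\alpha_{ij}=1\}$. Let $X_{ij}$ be the vector field of \eqref{eq:control} for $\alpha_{ij}=1$. Then \eqref{eq:control} reads
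\begin{equation}\label{eq:affine}
\dot x=\sum_{i<j}\alpha_{ij}(t)X_{ij}(x).
\end{equation}

\subsection{Main results}

\begin{theorem}[Shadowing]\label{thm:shadow}
Let $x(t)=(q(t),v(t))$, $0\le t\le T$, be an admissible motion of $N\ge2$ bodies, and let $\eps>0$. For all small $\mu$, the problem with masses $m_1,\dots,m_N,\mu$ has a solution on an interval $[0,T']$, with $|T'-T|<\eps$, such that:
\begin{enumerate}
\item[(1)] The states of the first $N$ bodies at times $0$ and $T'$ are $\eps$-close to $x(0)$ and $x(T)$. Their positions are $\eps$-close to $q(t)$ for all $t\le\min\{T,T'\}$.
\item[(2)] The last body is $\eps$-incoming at time $0$ and $\eps$-outgoing at time $T'$. Its kinetic energies at these times are $\eps$-close to $e(x(0))$ and $e(x(T))$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Construction of pushed motions]\label{thm:pushed}
Let $n\ge3$. Let $\gamma^-$ and $\gamma^+$ be solutions of the $n$-body problem on $[-T,0]$ and $[0,T]$, with the same angular momentum. Assume that their mutual distances are at most $R$ for $|t|\le1$, and that $T>T_0>1+2R^3/M$.

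For every $\eps>0$ there is a pushed motion whose weights vanish during its first and last $T-T_0$ units of time. On these two intervals its state is $\eps$-close to $\gamma^-|_{[-T,-T_0]}$ and $\gamma^+|_{[T_0,T]}$, respectively.
\end{theorem}

\section{Proof of the shadowing result}\label{sec:shadow}

We first reduce to motions in which one pair is pushed at a time. Then we describe one encounter. Finally we string $\OO(\mu^{-1/2})$ encounters together by a degree argument, which needs no estimates on derivatives.

\subsection{Preliminaries}

Call an admissible motion \emph{simple} if $[0,T]$ is divided by finitely many nodes, including $0$ and $T$, so that:
\begin{itemize}
\item between consecutive nodes the motion solves $\dot x=X_{ij}(x)$ for one \emph{active} pair $\{i,j\}$, and no third body lies on the segment $[q_i,q_j]$;
\item at the nodes no three bodies are collinear.
\end{itemize}

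\begin{lemma}\label{lem:simple}
Every admissible motion is a uniform limit of simple ones with the same $\E$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:affine} is affine in $\alpha$, so its solutions depend continuously on $\alpha$ in the weak-$*$ topology. Piecewise constant functions with values in the vertices of the simplex are weak-$*$ dense, and we may assume that $\alpha$ is one of them. If $d=3$, collinearity of three bodies has codimension two, and it suffices to perturb the initial state as in Section~\ref{sec:not}.

Let $d=2$ and let $\Delta$ be the oriented area of a triple. The sets $\{\Delta=0\}$ and $\{\Delta=\dot\Delta=0\}$ have codimension one and two. After perturbing the initial state, all the functions $\Delta$ have finitely many zeros along the motion, all simple and none at a node.

Let $t_*$ be the first of these zeros. On $[t_*-\sigma,t_*+\sigma]$, replace the active pair by a pair at minimal distance at time $t_*$. No third body lies on the segment of such a pair. The motion changes by $\OO(\sigma)$, and the positions on that interval change by $\OO(\sigma^2)$. So, for small $\sigma$, no three bodies are collinear at the new nodes $t_*\pm\sigma$. The later zeros persist, remain simple and away from the nodes, and no new ones appear. We treat them one after another in the same way.
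\end{proof}

From now on the given motion is simple.

\subsection{One encounter}

Put $\eta=\sqrt\mu$ and let $y$ be the position of the messenger. The state of the $N$ bodies will stay, outside encounters, in a fixed compact neighbourhood of the given motion on which $e>0$. The total energy will be $\E+\OO(\eta)$. Hence, whenever the messenger is at distance at least $\eta$ from all bodies,
\begin{equation}\label{eq:speed}
|\dot y|=\eta^{-1}\big(\sqrt{2e}+\OO(\eta)\big).
\end{equation}
The symbols $\OO$ and $o$ are uniform, and $o$ refers to $\eta\to0$. Collisions of the messenger with one body are regularized as in Appendix~\ref{app:enc}. We will exclude them at the end.

Relative to a body $j$, write
\[
z=y-q_j,\qquad V=|\dot z|,\qquad \n=\dot z/V,\qquad \beta=z-(z\cdot\n)\n .
\]
Given a constant $K$, we say that the messenger \emph{arrives} at $j$ if $\eta\le|z|\le2\eta$, $z\cdot\dot z<0$ and $|\beta|\le K\eta^2$. For a unit vector $\n$ define
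\[
S_\n(B)=\frac{(|B|^2-1)\n-2B}{|B|^2+1},\qquad B\in\n^\perp .
\]
This is an inverse stereographic projection. It is a homeomorphism of $\n^\perp$ onto $S^{d-1}\setminus\{\n\}$, and it tends to $\n$ as $|B|\to\infty$.

\begin{lemma}\label{lem:enc}
Suppose that the messenger arrives at $j$ with data $V,\n,\beta$. After a time $\OO(\eta^2)$ it leaves the ball $|z|\le\eta$, with $|\beta'|=\OO(\eta^2)$ and with direction
\[
\n'=S_\n(V^2\beta/m_j)+o(1).
\]
Meanwhile the positions of the $N$ bodies, the velocities $v_l$ for $l\ne j$, and $m_jv_j+\mu\dot y$ change by $\OO(\eta^2)$.

The exit data are analytic functions of the arrival data. There is an analytic function of the arrival data that vanishes exactly when a collision occurs, and in that case $\n'=-\n+o(1)$.
\end{lemma}

The proof is in Appendix~\ref{app:enc}.

\subsection{The itinerary}

On an interval with active pair $\{i,j\}$, introduce a new time by $ds=\sqrt{2e}\,dt/r_{ij}$. Then $Z=(x,t)$ solves
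\[
\frac{dZ}{ds}=Y_{ij}(Z):=\frac{r_{ij}}{\sqrt{2e}}\,\big(X_{ij}(x),1\big).
\]
Let $S$ be the length of this interval in the time $s$. To the interval we assign $\lfloor S/\eta\rfloor$ flights back and forth between $i$ and $j$. They are preceded by one flight to $i$ if the messenger is at neither body.

This defines a sequence of bodies $i_0,\dots,i_{k_*}$, with $k_*=\OO(1/\eta)$. To the $k$-th visit we attach a reference point $Z_k^0$ on the given motion. It starts at the node of the current interval and advances by $\eta$, in the time $s$, with each back and forth flight.

For $0\le k<k_*$, let $\n^0_{k+1}$ be the unit vector from $q_{i_k}$ to $q_{i_{k+1}}$ at $Z^0_k$. Choose $\n_0^0$ so that the line through $q_{i_0}(0)$ with this direction contains no other body. Choose $\n^0_{k_*+1}$ in the same way for $q_{i_{k_*}}(T)$. Since the motion is simple, there is $\theta\in(0,\pi/8)$, independent of $\eta$, such that:
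\begin{itemize}
\item the angle between $\n_k^0$ and $\n^0_{k+1}$ exceeds $3\theta$;
\item at $Z_k^0$, consider the cone with vertex $q_{i_k}$, axis $\n^0_{k+1}$ and half-angle $2\theta$, cut at the height of $q_{i_{k+1}}$ if $k<k_*$. It stays at distance greater than $\theta$ from the remaining bodies.
\end{itemize}
Next fix $K$ so large that $S_\n\big(2e\beta/(\eta^2m_j)\big)$ makes an angle less than $\theta$ with $\n$ whenever $|\beta|\ge K\eta^2/2$. This is required for all $j$ and all values of $e$ along the motion. Then fix $\sigma>0$, small in terms of $\theta$ and $K$. Finally take $\eta$ small in terms of $\sigma$.

The initial conditions depend on a parameter $p$ in the closure of the ball $P_0=\{p\perp\n_0^0:\ |p|<K\eta^2\}$. The $N$ bodies are in the state $x(0)$, and
\[
y-q_{i_0}=p-\eta\,\n^0_0,\qquad \dot y-v_{i_0}=\eta^{-1}\sqrt{2e(x(0))}\;\n_0^0 .
\]

\subsection{The induction}

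When the messenger arrives at $i_k$, let $\n_k,\beta_k$ be its data. Let $Z_k$ consist of the time and the state of the $N$ bodies, with the momentum $\mu\dot y=\OO(\eta)$ added to that of body $i_k$. Let $\pi_k$ be the orthogonal projection onto $(\n_k^0)^\perp$.

We construct open sets $P_0\supset P_1\supset\cdots\supset P_{k_*}$ with the following properties. For $p\in\overline P_k$ the messenger visits $i_0,\dots,i_{k-1}$ and then arrives at $i_k$, with data analytic in $p$, and
\begin{gather}
|Z_k-Z_k^0|\le\sigma,\qquad \n_k=\n_k^0+\OO(\sigma),\label{eq:ind1}\\
|\beta_k|=K\eta^2\ \text{ on }\partial P_k,\qquad \deg(\pi_k\beta_k,P_k,0)\ne0 .\label{eq:ind2}
\end{gather}
This holds for $k=0$. Assume that it holds for $k$, and write $i=i_k$, $j=i_{k+1}$.

\medskip\noindent\emph{The turn.}
By \eqref{eq:speed}, \eqref{eq:ind1} and Lemma~\ref{lem:enc}, the exit direction on $\overline P_k$ is
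\[
\n'(p)=S_{\n^0_k}\Big(\frac{2e(Z_k^0)}{\eta^2m_i}\,\pi_k\beta_k(p)\Big)+\OO(\sigma).
\]
On $\partial P_k$ we have $|\pi_k\beta_k|\ge K\eta^2/2$. Hence $\n'$ is within $\theta+\OO(\sigma)$ of $\n_k^0$ there, and so it lies outside the closed spherical cap of radius $\theta$ about $\n^0_{k+1}$.

By \eqref{eq:ind2}, $\pi_k\beta_k$ has nonzero degree over every point of the ball of radius $K\eta^2/2$. By the choice of $K$ and homotopy invariance, $\n'$ has nonzero degree over $\n^0_{k+1}$. Choose a connected component $P_k'$ of the preimage of the open cap on which this degree is nonzero. Then $\overline{P_k'}\subset P_k$, the map $\n'$ sends $\partial P_k'$ into the boundary of the cap, and it sends $P_k'$ onto the open cap.

In particular, some $p\in P_k'$ has $\n'$ at an angle at least $\theta/2$ from $-\n^0_k$, and so it has no collision in this encounter. By analyticity and connectedness,
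\begin{equation}\label{eq:null}
\text{the parameters in $P_k'$ with a collision at the $k$-th visit form a null set.}
\end{equation}

\medskip\noindent\emph{The flight.}
Let $k<k_*$ and $p\in\overline{P_k'}$. Follow the messenger from the exit time $t'$ until the first time $t_{k+1}$ at which $(q_j-y)\cdot\n^0_{k+1}=\eta$. As long as its speed is comparable to $1/\eta$ and its direction is within $3\theta/2$ of $\n_{k+1}^0$, we have, for some $c>0$,
\[
|y-q_i|\ge c\big(\eta+(t-t')/\eta\big),\qquad |y-q_j|\ge c\big(\eta+(t_{k+1}-t)/\eta\big),
\]
and the other bodies are at distance at least $\theta/2$. Integrating the inverse squares of these distances gives
\begin{equation}\label{eq:flight}
\int_{t'}^{t_{k+1}}|\ddot y|\,dt=\OO(1).
\end{equation}
So the speed and the direction change only by a relative amount $\OO(\eta)$, and the assumption holds up to $t_{k+1}$. The flight lasts $\OO(\eta)$. The crossing that defines $t_{k+1}$ is transversal, so $t_{k+1}$ is analytic in $p$.

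The flight is straight up to $\OO(\eta)$. Therefore the impact vector relative to $j$ at time $t_{k+1}$ satisfies
\[
\pi_{k+1}\beta_{k+1}=r_{ij}(Z_k^0)\,(\n'\cdot\n^0_{k+1})\,\pi_{k+1}\n'+\OO(\sigma).
\]
As a function of $\n'$, the main term is a homeomorphism of the cap onto a ball of radius bounded below, and it sends the centre to $0$. Hence $\beta_{k+1}$ is bounded away from zero on $\partial P_k'$, and $\deg(\pi_{k+1}\beta_{k+1},P_k',0)\ne0$.

Since $\beta_{k+1}\perp\n_{k+1}$, we have $|\pi_{k+1}\beta_{k+1}|\ge|\beta_{k+1}|/2$. By excision, the set
\[
P_{k+1}=\{p\in P_k':\ |\beta_{k+1}|<K\eta^2\}
\]
satisfies \eqref{eq:ind2}. For $p\in\overline P_{k+1}$ the messenger arrives at $j$. It has then travelled from within $\eta$ of $q_i$ to within $2\eta$ of $q_j$. Thus its direction during the flight is $(q_j-q_i)/r_{ij}+\OO(\eta)$, which gives the second part of \eqref{eq:ind1}.

\medskip\noindent\emph{The effect on the massive bodies.}
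Let $p\in\overline P_{k+1}$. By \eqref{eq:speed}, the time between the two arrivals is $\eta r_{ij}/\sqrt{2e}+o(\eta)$. Throughout the flight,
\[
\mu\dot y=\eta\sqrt{2e}\,\frac{q_j-q_i}{r_{ij}}+o(\eta).
\]
In passing from $Z_k$ to $Z_{k+1}$, this momentum is removed from body $i$ and added to body $j$. By Lemma~\ref{lem:enc} the encounter contributes only $\OO(\eta^2)$ to the corrected state. During the flight, the impulse of the messenger on the $N$ bodies is $\OO(\mu)$, by the estimate behind \eqref{eq:flight}. Apart from this they obey Newton's equations. Therefore
\begin{equation}\label{eq:euler}
Z_{k+1}=Z_k+\eta\,Y_{ij}(Z_k)+o(\eta),
\end{equation}
uniformly in $k$ and $p$.

This is Euler's scheme for the equation of the given motion. There is a bounded number of additional errors $\OO(\eta)$, which come from the nodes. The discrete Gronwall inequality gives
\begin{equation}\label{eq:close}
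Z_{k+1}-Z^0_{k+1}=o(1)
\end{equation}
uniformly. This proves the first part of \eqref{eq:ind1} and completes the induction.

\subsection{End of the proof of Theorem~\ref{thm:shadow}}

The set $P'_{k_*}$ is open, nonempty and contained in every $P'_k$. By \eqref{eq:null} it contains a parameter whose solution has no collision.

Fix a large $R$. Continue this solution after the last encounter, and backwards before the first one, until the messenger is at distance $R$ from the body concerned. The argument for \eqref{eq:flight} shows that these two flights are almost straight, last $\OO(\eta)$, and change the state of the $N$ bodies by $o(1)$. Now \eqref{eq:close} gives (1), and \eqref{eq:speed} gives the statement on the energies.

At the final time, the component of $y-q_l+t(\dot y-v_l)$ along the direction of flight is at least $R-C+ct/\eta$ for all $t\ge0$, with $C$ and $c>0$ independent of $R$ and $\eta$. So the messenger is $\eps$-outgoing if $R$ is large and $\eta$ is small. The same argument applies at the initial time. \qed

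\section{Construction of pushed motions}\label{sec:pushed}

We prove Theorem~\ref{thm:pushed}. We first join $\gamma^-(0)$ to $\gamma^+(0)$ using forces of both signs. Then we dilate the resulting curve until all these forces are weaker than gravity.

\subsection{A linear control problem}

Let $\D=\{\xi\in\R^n:\sum m_i\xi_i=0\}$, with the scalar product $\sum m_i\xi_i\xi_i'$. Configurations belong to $\D\otimes\R^d$. To real numbers $a_{ij}=a_{ji}$ we associate the operator
\[
(A\xi)_i=\frac1{m_i}\sum_{j\ne i}a_{ij}(\xi_i-\xi_j).
\]
The map $(a_{ij})\mapsto A$ is injective. By counting dimensions, it is an isomorphism onto the symmetric operators of $\D$. The identity corresponds to $a_{ij}=m_im_j/M$.

Newton's equations are $\ddot q=-Aq$ with $a_{ij}=m_im_j/r_{ij}^3$. A collision-free solution of $\ddot q=-A(t)q$, with $A$ bounded, is a pushed motion as soon as
\begin{equation}\label{eq:weaker}
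a_{ij}(t)\le m_im_j/r_{ij}(t)^3\qquad\text{for all } i\ne j .
\end{equation}

\begin{lemma}\label{lem:linear}
Let $x$ and $x'$ be states with the same angular momentum. There is a piecewise constant symmetric $A(\tau)$, and a collision-free solution of $q''=-A(\tau)q$ on an interval $[0,\tau_1]$, whose initial and final states are arbitrarily close to $x$ and $x'$.
\end{lemma}

\begin{proof}
Taking components along the axes of $\R^d$, a state is a $d$-tuple $(W^1,\dots,W^d)$ of vectors in the symplectic space $(\D\times\D,\omega)$, whose dimension is $2n-2\ge4$. The components of the angular momentum are $J_{ab}=\omega(W^a,W^b)$.

We claim that $J$ is an open map on the set of states. Let $\lambda\ne0$ be skew. The differential of $\sum\lambda_{ab}J_{ab}$ vanishes only if $\sum_b\lambda_{ab}W^b=0$ for all $a$. In that case the $W^a$ span a space of dimension at most $d-2$. They are not all zero, so $J$ is a submersion unless $d=3$ and they span a line. In this last case $J=0$, and the state is a limit of states whose vectors span an isotropic plane. At those states $J=0$ and $J$ is a submersion. The claim follows.

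Linearly independent tuples form an open dense set. Their images under $J$, taken near $x$ and near $x'$, are therefore open and dense near the common value of $J$. After small perturbations we may thus assume that $x$ and $x'$ are independent tuples with the same $J$. By Witt's theorem \cite[Chapter III]{Ar}, a linear isomorphism between two subspaces of a symplectic space that preserves the form extends to a symplectic automorphism. So $x'=gx$ for some $g\in\mathrm{Sp}(\D\times\D)$.

The fundamental matrices of the equations $q''=-A(\tau)q$, with $A$ piecewise constant, form a semigroup in $\mathrm{Sp}(\D\times\D)$. It contains all the rotations generated by $A=\mathrm{Id}$. Its closure contains the shears $(q,v)\mapsto(q,v+Sq)$ with $S$ symmetric: take $A=-S/\epsilon$ during a time $\epsilon\to0$. The rotations and shears form a set closed under inversion that generates the symplectic group. Hence the semigroup is dense.

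Choose $A$ whose fundamental matrix is close to $g$. Collisions have codimension $d\ge2$, so a further small perturbation of the initial state avoids them.
\end{proof}

\subsection{Dilation}\label{sec:inflate}

Apply Lemma~\ref{lem:linear} to $\gamma^-(0)$ and $\gamma^+(0)$. Extend the resulting curve $q(\tau)$ to $[-T,\tau_1+T]$ by solutions of Newton's equations. The two extensions are as close as we wish to $\gamma^-$ and $\gamma^+$. On the whole interval $q''=-A(\tau)q$, where $a_{ij}=m_im_j/r_{ij}^3$ outside $[0,\tau_1]$.

Let $u(\tau)>0$ be a function with Lipschitz derivative, and define
\[
Q(t)=\frac{q(\tau)}{u(\tau)},\qquad dt=\frac{d\tau}{u(\tau)^2}.
\]
Then $\dot Q=uq'-u'q$ and $\ddot Q=-(u^4A+u^3u''\,\mathrm{Id})\,Q$. The mutual distances of $Q$ are $r_{ij}/u$, where $r_{ij}$ are those of $q$. So condition \eqref{eq:weaker} for $Q$ is
\begin{equation}\label{eq:ineq}
u\,a_{ij}+u''\,\frac{m_im_j}{M}\le\frac{m_im_j}{r_{ij}^3}.
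\end{equation}

We take $u=1-(1-u_*)\delta$, where $0<u_*<1$. With $c=1/T_0$, the function $\delta$ is given for $\tau\le\tau_1$ by
\[
\delta(\tau)=\begin{cases}
0,&\tau\le-T_0,\\
(1+c\tau)^2/(1-c),&-T_0\le\tau\le-1,\\
1-c\tau^2,&-1\le\tau\le0,\\
1,&0\le\tau\le\tau_1,
\end{cases}
\]
and it is extended by $\delta(\tau_1+\tau)=\delta(-\tau)$ for $\tau\ge0$. It takes values in $[0,1]$ and has a Lipschitz derivative.

On $[0,\tau_1]$, condition \eqref{eq:ineq} reads $u_*a_{ij}\le m_im_j/r_{ij}^3$. It holds if $u_*$ is small, because $q$ and $A$ do not depend on $u_*$. Outside $[0,\tau_1]$, it is equivalent to
\[
\delta''+M\delta/r_{ij}^3\ge0 .
\]
For $\tau<-1$ this is clear, since $\delta$ is convex there. For $-1<\tau<0$ it follows from $2c\le M(1-c)/r_{ij}^3$, that is, from $2r_{ij}^3\le M(T_0-1)$. The latter holds by the choice of $T_0$, provided the extension is close enough to $\gamma^-$. The range $\tau>\tau_1$ is symmetric.

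Hence $Q$ is a pushed motion. During its first and last $T-T_0$ units of time $u=1$, so it coincides there with the Newtonian extensions. This proves Theorem~\ref{thm:pushed}. \qed

\section{Small bodies in the $n$-body problem}\label{sec:appl}

\subsection{A distant pair of small bodies}

We prove Theorem~\ref{thm:main}. Fix $\epsilon_0>0$, small compared with $\eps$. Let $Q(t)$, $0\le t\le T_1$, be a pushed motion given by Theorem~\ref{thm:pushed}. Its weights $w_{ij}$ vanish outside $[t_1,t_2]$, where $t_1=T_1-t_2=T-T_0$.

Let $H_Q(t)$ be its energy. Since $\gamma^\pm$ have the same energy, we may assume that $|H_Q(T_1)-H_Q(0)|<\epsilon_0/2$. Fix $C>0$ such that
\begin{equation}\label{eq:C}
2\big(C+H_Q(0)-H_Q(t)\big)\ge\sum_{i<j}w_{ij}(t)\qquad\text{for all }t .
\end{equation}

Consider two bodies $a$ and $b$ of mass $\nu$, isolated for the moment. Their relative position $z=q_a-q_b$ has energy $h=\nu|\dot z|^2/4-\nu^2/|z|$. On $[t_1,t_2]$, let $z$ move on a circular orbit with $h=-C$. Its radius is $\ell=\nu^2/(2C)$.

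Outside $[t_1,t_2]$, continue $z$ under the additional repulsive potential $\kappa/|z|^2$, where $\kappa=(C+\epsilon_0)\ell^2$. This is a pushed motion of the pair, with weight $w_{ab}=2\kappa/|z|^2$ there, and
\[
h+\frac{\kappa}{|z|^2}=\epsilon_0,\qquad
\frac{d^2}{dt^2}\,\frac{\nu|z|^2}4=2\epsilon_0+\frac{\nu^2}{|z|}\ge2\epsilon_0 .
\]
So at the times $0$ and $T_1$ we have $|z|\ge2(\epsilon_0/\nu)^{1/2}t_1$. The bodies approach each other at time $0$ and separate at time $T_1$. As $\nu\to0$, at these two times $|z|$ and $|\dot z|$ tend to infinity, $\kappa/|z|^2\to0$, and the kinetic energy of the pair tends to $\epsilon_0$.

Put $\E=H_Q(0)+2\epsilon_0$ and $e(t)=\E-H_Q(t)-h(t)$. Then
\[
e(t)=\begin{cases}
\epsilon_0+\kappa/|z|^2,&t\le t_1,\\
2\epsilon_0+C+H_Q(0)-H_Q(t),&t_1\le t\le t_2,\\
\epsilon_0+\kappa/|z|^2+H_Q(0)-H_Q(T_1),&t\ge t_2 .
\end{cases}
\]
By \eqref{eq:C}, we always have $e\ge\epsilon_0/2$ and $2e\ge w_{ab}+\sum_{i<j} w_{ij}$. Moreover, $e(0)$ and $e(T_1)$ are less than $2\epsilon_0$ for small $\nu$.

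Define a control for the $n+2$ bodies by
\[
\alpha_{ij}=\frac{w_{ij}}{2e},\qquad \alpha_{ab}=\frac{w_{ab}}{2e},\qquad
\alpha_{1a}=1-\alpha_{ab}-\sum_{i<j\le n}\alpha_{ij},
\]
with all other entries equal to zero. It takes values in the simplex. The entry $\alpha_{1a}$ assigns the spare time of the messenger to long flights between body $1$ and the pair.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:bounded}}

Fix $\nu$ small. Choose a unit vector $\mathbf u$ making an angle at least $\pi/4$ with both lines $\R\dot z(0)$ and $\R\dot z(T_1)$. Write
\[
q_a=L\mathbf u+\zeta+z/2,\qquad q_b=L\mathbf u+\zeta-z/2 .
\]
Consider \eqref{eq:control} for the $n+2$ bodies, with the above $\E$ and $\alpha(t)$, in the variables $(q_1,\dots,q_n,\zeta,z)$ and their velocities. On compact sets, every term that couples the pair with the first $n$ bodies through gravity or through $\alpha_{1a}$ is $\OO(1/L)$. The system obtained by dropping these terms has the solution $(Q(t),0,z(t))$.

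By continuous dependence, for large $L$ there is an admissible motion of the $n+2$ bodies as close as we wish to this solution.

We check that $a$ and $b$ are outgoing at time $T_1$. By the choice of $\mathbf u$, for $t\ge0$,
\[
\big|L\mathbf u\pm(z+t\dot z)/2\big|\ge c\,(L+t|\dot z|)-|z|,\qquad |z+t\dot z|\ge c\,(|z|+t|\dot z|),
\]
with an absolute constant $c>0$. The state of the first $n$ bodies is bounded independently of $\nu$ and $L$. So $a$ and $b$ are $(\eps/2)$-outgoing if $\nu$ is small and then $L$ is large. In the same way they are $(\eps/2)$-incoming at time $0$.

Theorem~\ref{thm:shadow}, applied with $N=n+2$ and a sufficiently small error, now gives Theorem~\ref{thm:main}. \qed

\medskip
For Corollary~\ref{cor:bounded}, let $R$ bound the mutual distances along the two half-orbits, and take $T>T_0>1+2R^3/M$. Apply Theorem~\ref{thm:main} to the solutions determined by $\gamma^\pm(\pm T)=x^\pm$. \qed

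\begin{remark}\label{rem:two}
Suppose that $\gamma^\pm$ only have the same angular momentum. Replace the pair by one body $a$ of mass $\nu$, starting at $L\mathbf u$ with a velocity of size $\nu^{-1/4}$ orthogonal to $\mathbf u$. Choose $\E$ so large that $2(\E-H_Q-1)\ge\sum w_{ij}$, and define $\alpha$ as above. The same proof gives the conclusion of Theorem~\ref{thm:main} in the $(n+2)$-body problem, with one change: the kinetic energy of the messenger is bounded independently of $\nu$ and $\mu$, but it is not small.
\end{remark}

\subsection{Final motions}

We prove Corollary~\ref{cor:channels}. For a block $B$ of a channel, let $c_B$ be its centre of mass. Additional bodies count as singletons.

\begin{lemma}\label{lem:channel}
Fix $k>0$ and a compact set of elliptic, non-rectilinear Kepler states for each pair of a channel. There is $R_0$ such that the following holds whenever the additional masses are at most $1$. Suppose that at time $0$ the pairs are in these sets and
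\[
|c_B-c_{B'}+t(\dot c_B-\dot c_{B'})|\ge R_0+kt\qquad\text{for all }B\ne B',\ t\ge0 .
\]
Then the solution ends in the channel. For all $t\ge0$, the velocities $\dot c_B$ and the Kepler energies and angular momenta of the pairs change only by $\OO(1/R_0)$.
\end{lemma}

The proof is in Appendix~\ref{app:channel}.

We construct a solution $\gamma^+$ with integrals $E$ and $J$. Choose ellipses for the pairs of $\mathcal P^+$ whose energies add up to less than $E$. This is possible because the channel is open at $E$. There are at least two blocks, since $n\ge3$. Choose distinct velocities $b_B$ for them, with zero total momentum, whose kinetic energy makes up the difference to $E$. If $d=3$, take them in a plane orthogonal to the part of $J$ not carried by the pairs.

Let $c_B^0$ be a common multiple of the vectors $b_B$ rotated by a right angle in their plane, chosen to supply this part of $J$. Consider the states
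\[
c_B=\rho\, b_B+c_B^0/\lambda,\qquad \dot c_B=\lambda b_B .
\]
Their angular momentum is $J$. For large $\rho$, their energy equals $E$ for some $\lambda=1+\OO(1/\rho)$. Let $\gamma^+$ be the solution starting at this state.

By Lemma~\ref{lem:channel}, $\gamma^+$ is defined for all $t\ge0$. Along it, $\dot c_B=b_B+\OO(1/\rho)$ and $c_B=(\rho+t)b_B+\OO(1+t/\rho)$. So, for large $\rho$, every state $\gamma^+(T)$ satisfies the hypothesis of the lemma with room to spare. The hypothesis survives a small perturbation and the addition of three $\eps$-outgoing bodies, if $\eps$ is small.

Construct $\gamma^-$ by time reversal from $\mathcal P^-$, $E$ and $-J$. Theorem~\ref{thm:main} and Lemma~\ref{lem:channel} give the first claim. For the second, take $\gamma^-$ as in the proof of Corollary~\ref{cor:bounded}, and let $J$ be the angular momentum of $x^-$. \qed

\subsection{One small body}

We prove Theorem~\ref{thm:one}. Put $\E=H(x)+\eps/2$. Let $\mathcal X$ be the set of planar states with $e>0$ and with centre of mass at rest at the origin. Let $\mathcal B\subset\mathcal X$ be a small ball about $x$.

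For positive numbers $\lambda_{ij}$, put $F=\sum\lambda_{ij}/r_{ij}^2$ and
\[
X_\lambda=\sum_{i<j}\frac{\lambda_{ij}}{r_{ij}^2F}\,X_{ij}.
\]
Let $\mathcal R$ be the open set of states reached from $\mathcal B$ by following finitely many fields $X_\lambda$ forward in time. These trajectories are admissible motions. By Theorem~\ref{thm:shadow}, it suffices to show that $I$ is unbounded on $\mathcal R$. Assume on the contrary that $I\le R_1^2$ on $\mathcal R$, and let $\overline{\mathcal R}$ be its closure in $\mathcal X$.

\medskip\noindent\emph{Step 1: $\overline{\mathcal R}$ is invariant under each $X_\lambda$ in both time directions.}
This is the usual argument from volume preservation in control theory, compare \cite{Lo}. The repulsive force in $X_\lambda$ is $-(e/F)\nabla F$. Hence $\kappa=e/F$ is a first integral. The divergence of $X_\lambda$ is $\dot F/F=\dot e/e$, so the measure $dq\,dv/e$ is preserved.

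Let $\mathcal W=\mathcal R\cap\{\kappa_1<\kappa<\kappa_2\}$, with $\kappa_1>0$. On $\mathcal W$ we have $H+\kappa F=\E$ and $U\le CF^{1/2}$. So $F$ and the velocities are bounded, and $e$ is bounded below. Thus $\mathcal W$ is relatively compact in $\mathcal X$ and has finite measure.

For $t>0$ the flow maps $\mathcal W$ into itself and preserves the measure. Its image is therefore dense in $\mathcal W$, and the flow maps $\overline{\mathcal W}$ onto itself. Every point of $\overline{\mathcal R}$ lies in such a set $\overline{\mathcal W}$.

\medskip\noindent\emph{Step 2: controls of both signs.}
We use Bony's argument \cite{Bony}. Let $x_1$ be a point of $\overline{\mathcal R}$ nearest to a state $x_2$. By Step 1, $x_2-x_1$ is orthogonal to every $X_\lambda(x_1)$. These vectors span the same space as the $X_{ij}(x_1)$.

Consider a solution in $\mathcal X$ of $\dot x=\sum c_{ij}(t)X_{ij}(x)$, with continuous real coefficients. By the orthogonality just noted, its squared distance $\Delta$ to $\overline{\mathcal R}$ satisfies $\dot\Delta\le C\Delta$ while it is small. So if the solution starts in $\overline{\mathcal R}$, it stays there.

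At a non-collinear planar configuration, the vectors $\nabla r_{ij}$ span all systems of forces with zero resultant and zero torque. Also $q\cdot\nabla\log r_{ij}=1$. Consequently $\overline{\mathcal R}$ contains each of the following curves in $\mathcal X$ whenever it contains its initial point:
\begin{enumerate}
\item[(a)] a segment along which the configuration is fixed and non-collinear, and $J$ and $\dot I$ are constant (here $\sum c_{ij}=0$);
\item[(b)] a curve $(q,\dot q)$, with $q$ of class $C^2$ and non-collinear, along which $J$ is constant and $\ddot I/2=2\E+U$ (here $\sum c_{ij}=1$).
\end{enumerate}

\medskip\noindent\emph{Step 3: a path of shapes.}
Let $\Sigma$ be the sphere $I=1$ in the configuration space, which has dimension $D=2n-2\ge4$. We use the mass metric. In the plane $U$ is subharmonic, and it is homogeneous of degree $-1$. So its Laplacian on $\Sigma$ is at least $(D-3)U$, which is bounded below by a positive constant.

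The gradient flow of $U$ on $\Sigma$ therefore expands volume exponentially, and no open set can remain forever in a compact set $\{U\le U_*\}$. Fix $U_*>0$ with $2\E+U_*/R_1\ge1$. There is then a gradient line $\xi(s)$, parametrized by arc length, that starts at the normalized configuration of a non-collinear state of $\mathcal B$ and ends at a point with $U>U_*$.

The collinear configurations form an invariant set of the gradient flow, so this line avoids them. Identify the plane with $\mathbb C$. By rotation invariance, $\xi'$ is orthogonal to $i\xi$.

\medskip\noindent\emph{Step 4: the contradiction.}
Put $\rho=\sqrt I$ and write $v=\dot\rho\, q/\rho+Jiq/\rho^2+v^\perp$, with $v^\perp$ orthogonal to $q$ and $iq$. Define
\[
G=\rho^2\big(2e+|v^\perp|^2\big)=2\E\rho^2+2\rho\,U(q/\rho)-\rho^2\dot\rho^2-J^2 .
\]
At the chosen state of $\mathcal B$ we have $G=2g^2$ for some $g>0$. Starting from the values of $\rho,\dot\rho$ and $J$ at that state, define $q=\rho e^{i\vartheta}\xi(s)$ by
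\[
\rho\ddot\rho+\dot\rho^2=2\E+U(\xi(s))/\rho,\qquad \dot\vartheta=J/\rho^2,\qquad \dot s=g/\rho^2 .
\]
Differentiating $G$ gives $\dot G=2\rho\,\frac{d}{dt}U(\xi)\ge0$. Since $|v^\perp|=g/\rho$, it follows that $2e\rho^2=G-g^2\ge g^2$. So the curve stays in $\mathcal X$.

Its initial state is joined to the chosen state by a segment of type (a), and the curve itself is of type (b). Hence it lies in $\overline{\mathcal R}$, and $\rho\le R_1$. The inequality $G\ge2g^2$ bounds $\rho$ below and $|\dot\rho|$ above. Thus the end of the gradient line is reached in finite time.

There we use (a) to set $v^\perp=0$, and we continue the same equations with $\dot s=0$. Now $G$ is constant and positive, so the curve remains in $\overline{\mathcal R}$ for all later times. But $\ddot I/2\ge2\E+U_*/R_1\ge1$, which contradicts $I\le R_1^2$. \qed

\appendix

\section{Proof of Lemma~\ref{lem:enc}}\label{app:enc}

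Put $r=|z|$ and $m=m_j+\mu$. Then $\ddot z=-mz/r^3+f$, where $f$ is a bounded analytic function of the positions. The other bodies, and the centre of mass of $j$ and the messenger, have bounded accelerations. Introduce
\[
h=\tfrac12|\dot z|^2-m/r,\qquad
\Lambda=(|\dot z|^2-m/r)z-(z\cdot\dot z)\dot z=|\dot z|^2\beta-mz/r .
\]
With Sundman's time $dt=r\,d\tau$ one obtains Sperling's equations \cite{Sp}:
\begin{gather*}
z''=2hz-\Lambda+r^2f,\qquad r''=2hr+m+r\,z\cdot f,\\
h'=z'\cdot f,\qquad \Lambda'=2(z'\cdot f)z-(z\cdot f)z'-(z\cdot z')f .
\end{gather*}
Together with the equations for the remaining coordinates, they form an analytic system, also at $r=0$. This is our regularization.

At arrival, $h=V^2/2+\OO(1/\eta)$ and $V$ is comparable to $1/\eta$. As long as $r\le2\eta$ and $V^2/4\le h\le V^2$, we have
\[
\frac{d}{dt}(z\cdot\dot z)=2h+\frac mr+z\cdot f\ge\frac12|\dot z|^2,\qquad |z\cdot\dot z|=\OO(1).
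\]
Hence $\int|\dot z|^2dt=\OO(1)$. Since $|\dot z|^2\ge2h$, the elapsed time is $\OO(\eta^2)$. By the Cauchy--Schwarz inequality the path has length $\OO(\eta)$. It follows that
\[
\Delta h=\OO(\eta),\qquad \Delta\Lambda=\OO(\eta^2),\qquad \Delta(z\wedge\dot z)=\OO(\eta^3).
\]
In particular the bounds on $h$ persist.

As $r''>0$, the distance $r$ has a unique minimum, which depends analytically on the arrival data. It vanishes exactly when there is a collision. Since $|z\wedge\dot z|=\OO(\eta)$, this minimum is $\OO(\eta^2)$. Afterwards $r$ increases and crosses the value $\eta$ transversally. At that moment the speed is $V'=V(1+o(1))$ and $|\beta'|=\OO(\eta^2)$. The claims on the $N$ bodies follow from the bound on the elapsed time.

At arrival $z/r=-\n+\OO(\eta)$, and at exit $z/r=\n'+\OO(\eta)$. Put $B=V^2\beta/m$ and $B'=V'^2\beta'/m$. The near conservation of $\Lambda$ and of $z\wedge\dot z$ gives
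\[
B+\n=B'-\n'+o(1),\qquad B\wedge\n=B'\wedge\n'+o(1).
\]
The second relation implies $|B'|=|B|+o(1)$. Contract it with the first one, using $(a\wedge b)c=(b\cdot c)a-(a\cdot c)b$. This yields
\[
B-|B|^2\n=-B'-|B'|^2\n'+o(1).
\]
Adding the first relation, we get $2B+(1-|B|^2)\n=-(1+|B|^2)\n'+o(1)$, which is the formula for $\n'$.

Finally, if there is a collision then $z\wedge\dot z=\OO(\eta^3)$ at arrival. So $B=o(1)$ and $\n'=-\n+o(1)$. \qed

\section{Proof of Lemma~\ref{lem:channel}}\label{app:channel}

Consider the maximal interval on which $|c_B-c_{B'}|\ge(R_0+kt)/2$ and the Kepler energy and angular momentum of each pair stay in a fixed small neighbourhood of their initial ranges. On this interval the pairs have bounded size and bounded relative velocity, and they do not collide.

If $R_0$ is large, the acceleration that one block produces on a body of another is $\OO\big((R_0+kt)^{-2}\big)$. Its integral is $\OO(1/R_0)$. Hence the Kepler energies, the Kepler angular momenta and the velocities $\dot c_B$ change by $\OO(1/R_0)$. The centres deviate from their initial straight lines by $\OO(t/R_0)$. For large $R_0$ these estimates improve the defining bounds strictly, so the interval is $[0,\infty)$. \qed

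\end{document}
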